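\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,geometry,enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{re}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\T}{\mathrm{T}}
\DeclareMathOperator{\arccot}{arccot}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}

\begin{document}
\title[Liouville type theorems without growth conditions]{Liouville type theorems for special Lagrangian equations in half spaces without growth conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all solutions of the special Lagrangian equation with supercritical phase in a half space with quadratic boundary data, in every dimension and with no condition at infinity. They are parametrized by their normal derivatives on the boundary, which are exactly the concave quadratic polynomials of rank at most two. According to this rank, a solution is a quadratic polynomial, grows cubically, or grows exponentially. In an exterior domain in the half space, every solution is at bounded distance from exactly one of these. The proof rests on a uniqueness theorem for global solutions of fully nonlinear obstacle problems.
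\end{abstract}
\maketitle

\section{Introduction}

By the theorem of J\"orgens \cite{JO}, Calabi \cite{CA} and Pogorelov \cite{PO}, convex entire solutions of $\det D^2u=1$ are quadratic polynomials, and Caffarelli and Li \cite{C-LI} obtained quadratic asymptotics in exterior domains. Neither result needs a growth condition. In a half space with quadratic boundary data, the corresponding theorems of Savin \cite{SA2} and of Jia, Li and Li \cite{JIA-LI-LI} assume quadratic growth, and there are nonquadratic solutions without it \cite{SA2,M}. In the half plane all solutions were found by Wang and Zhou \cite{W-Z}.

The situation is similar for the special Lagrangian equation
\begin{equation}\label{eq:sl}
\sum_{i=1}^n\arctan\lambda_i(D^2u)=\Theta,\qquad \frac{(n-2)\pi}2<\Theta<\frac{n\pi}2,
\end{equation}
with supercritical phase. Yuan \cite{Y} proved that entire solutions are quadratic, and Li, Li and Yuan \cite{LI-LI-Y} treated exterior domains, again with no growth condition. Recently Li and Liu \cite[Theorem 5.3 and Corollary 5.4]{LI-LIU} obtained half space versions of both results, for critical and supercritical phases, under the hypothesis $|u|\le C(1+|x|^2)$. Explicit nonquadratic special Lagrangian submanifolds swept out by quadrics were constructed by Lawlor \cite{LA} and Joyce \cite{J}. For their potentials, see Warren \cite{Warren} and Tsai, Tsui and Wang \cite{T-T-W}.

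In this paper we remove the growth condition and determine all solutions of \eqref{eq:sl} in a half space with quadratic boundary data. For a polynomial $p$ of degree at most two on $\R^{n-1}=\partial\R^n_+$, put
\begin{equation}\label{eq:beta0}
A=D^2p,\qquad \beta_0=\sum_{i=1}^{n-1}\arctan\lambda_i(A)+\frac\pi2-\Theta .
\end{equation}
Our main theorem is the following.

\begin{thm}\label{thm:main}
Let $n\ge2$, and consider solutions $u\in C^\infty(\R^n_+)\cap C(\overline{\R^n_+})$ of \eqref{eq:sl} in $\R^n_+$ with $u=p$ on $\partial\R^n_+$. If $\beta_0\le0$, there is no solution. If $\beta_0>0$, then:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=28pt]
\item Every solution is real analytic in $\overline{\R^n_+}$ and is a polynomial of degree at most two in $x'$ for each fixed $x_n$.
\item The map $u\mapsto u_n(\cdot,0)$ is a bijection from the set of solutions onto the set of concave polynomials of degree at most two whose Hessian has rank $m\le2$.
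\item If $m=0$, then $u$ is a quadratic polynomial. Otherwise there are $c,\gamma>0$ such that for each $x'$, as $t\to\infty$,
$$u(x',t)\sim ct^3\quad\text{if }m=1,\qquad u(x',t)\sim ce^{\gamma t}\quad\text{if }m=2.$$
\end{enumerate}
\end{thm}

\begin{re}
The solutions are written down in Section 4, and their gradient graphs are pieces of Joyce's evolving paraboloids or of cylinders over them. An example with $n=3$, $\Theta=\pi$ and $m=2$ is
$$u=\frac12(x_1^2+x_2^2)\coth\frac{1+x_3}2+\sinh(1+x_3).$$
The ranks $m\ge3$ correspond exactly to the solutions whose gradient blows up on a hyperplane $\{x_n=T\}$; see Theorem \ref{thm:slab}. For $n=2$, \eqref{eq:sl} reads $\det(D^2u+\cot\Theta\, I)=\sin^{-2}\Theta$, so this case is covered by \cite{W-Z}. The critical phase cannot be included in general, as harmonic functions in the half plane show.
\end{re}

No new behavior at infinity appears in exterior domains.

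\begin{thm}\label{thm:ext}
Let $u\in C^\infty(\overline{\R^n_+}\setminus B_1)$ solve \eqref{eq:sl}, with $u=p$ on $\partial\R^n_+\setminus B_1$. Then $\beta_0>0$, and there is exactly one solution $u_\infty$ in Theorem \ref{thm:main} such that $u-u_\infty$ is bounded.
\end{thm}

The next statement follows at once from these two theorems. It replaces the growth condition of \cite{LI-LIU} by a sharp one-sided condition on a single ray.

\begin{cor}\label{cor:ray}
Assume that $\liminf_{t\to\infty}t^{-3}u(0,t)\le0$. If $u$ is as in Theorem \ref{thm:main}, then it is a quadratic polynomial. If $u$ is as in Theorem \ref{thm:ext}, then it differs from a quadratic polynomial by a bounded function.
\end{cor}

Without a growth condition, \eqref{eq:sl} is not uniformly elliptic along $u$. To prove Theorem \ref{thm:main} we take the Legendre transform of $u+\frac\kappa2|x|^2$, extended by $+\infty$ to the lower half space. In the interior this is the Lewy rotation used in \cite{Y}. The boundary opens up into a contact set, as a point singularity does in Savin's obstacle problem for the Monge-Amp\`ere equation \cite{SA1}. We arrive at
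\begin{equation}\label{eq:obs}
w\ge0,\qquad F(D^2w)=\chi_{\{w>0\}}\quad\text{a.e.},
\end{equation}
where
\begin{equation}\label{eq:H}
\begin{gathered}
F\text{ is convex and uniformly elliptic},\quad F(0)=0,\\
F\text{ is differentiable at every }Z\ge0\text{ with }F(Z)=1.
\end{gathered}
\end{equation}
A \emph{global solution} is a solution of \eqref{eq:obs} in $\R^n$ with $D^2w\in L^\infty(\R^n)$. We call it \emph{monotone} if $w_n\ge0$ and $w_n\not\equiv0$, and a \emph{half space solution} if $w=c\,((y\cdot\nu-\tau)^+)^2$. Its contact set $K=\{w=0\}$ is convex, and $\cC=\{e\mid K+e\subset K\}$ denotes the recession cone of $K$.

\begin{thm}\label{thm:obs}
Let $F$ satisfy \eqref{eq:H}, and let $w$ be a monotone global solution which is not a half space solution.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=28pt]
\item There are $\eta\in(0,1)$ and a quadratic form $q\ge0$, the blow-down of $w$, such that $F(D^2q)=1$ and
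\begin{equation}\label{eq:rate}
w-q=O(|y|^{2-\eta}),\qquad D(w-q)=O(|y|^{1-\eta/2})\qquad\text{as }|y|\to\infty.
\end{equation}
Moreover, $\cC$ is a closed half space of the linear space $\{q=0\}$.
\item If $\tilde w$ is another such solution with the same $q$ and $\cC$, then $w(y)=\ell^2\tilde w((y-z)/\ell)$ for some $\ell>0$ and $z\in\R^n$.
\end{enumerate}
\end{thm}

For the Laplacian this is contained in the classification of global solutions by Sakai \cite{SAK} ($n=2$, see also \cite{S-W}), Eberle, Shahgholian and Weiss \cite{E-S-W} ($n\ge6$), and Eberle, Figalli and Weiss \cite{E-F-W} (all $n$). For nonlinear $F$, Eberle and Yu \cite{E-Y} classified the solutions with compact contact sets. Recently Cao and Li \cite{CAO-LI} studied noncompact contact sets, describing the blow-down and the cross sections of $K$. Theorem \ref{thm:obs} overlaps with their work, at least in part (i), and we claim no priority over it. Our proof does not use it.

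From \cite{E-S-W,E-F-W} we take the plan of matching two solutions at large scales, ordering them by the Alt-Caffarelli-Friedman formula, and sliding. The Newtonian potential on which those papers rely is not available here. We replace it by a three ball inequality, in the spirit of Simon \cite{SI}, for the difference of two solutions. This treats all dimensions at once and requires no expansion beyond \eqref{eq:rate}.

The paper is organized as follows. Parts (i) and (ii) of Theorem \ref{thm:obs} are proved in Sections 2 and 3. In Section 4 we construct the explicit solutions and show that they realize every possible asymptotic behavior. Theorem \ref{thm:main} is proved in Section 5, and the last section treats exterior domains.

We use the following notation.
\begin{itemize}[leftmargin=10pt]
\item $x=(x',x_n)$, $\R^n_+=\{x_n>0\}$, and $B_r=B_r(0)$. Subscripts on $u$ and $w$ denote derivatives.
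\item $f^\pm=\max\{\pm f,0\}$ and $\|f\|_r^2=|B_r|^{-1}\int_{B_r}f^2$.
\item $w^{\ell,z}(y)=\ell^2w((y-z)/\ell)$ for $\ell>0$. If \eqref{eq:rate} holds, we set $w^{0,z}=q(\cdot-z)$. Then $w^{\ell,z}(y)$ is jointly continuous for $\ell\ge0$.
\item $\theta(M)=\sum_i\arccot\lambda_i(M)$ for a symmetric matrix $M$ of any size, where $\arccot$ takes values in $(0,\pi)$.
\item $\vartheta=n\pi/2-\Theta\in(0,\pi)$. Thus \eqref{eq:sl} reads $\theta(D^2u)=\vartheta$, and $\beta_0=\vartheta-\theta(A)$.
\end{itemize}

\section{Asymptotic behavior of monotone global solutions}

In this section we prove Theorem \ref{thm:obs}(i). Let $\mathcal M^\pm$ be the Pucci operators associated with $F$. We call $f$ a subsolution if $\mathcal M^+(D^2f)\ge0$ and a supersolution if $\mathcal M^-(D^2f)\le0$, in the viscosity sense, and we write $f\in\mathscr S$ if both hold. We use freely the basic theory in \cite{C-C}: the ABP estimate, the Harnack and weak Harnack inequalities, H\"older estimates, the local maximum principle and the Evans-Krylov estimate. Where $F(D^2w)=1$, we have $w\in C^{2,\alpha}$, $w_e\in\mathscr S$, and $w_{ee}$ is a supersolution. Constants may depend on the solutions under consideration.

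If $v,\tilde v$ solve \eqref{eq:obs} and $d=v-\tilde v$, then $F(D^2v)=1\ge F(D^2\tilde v)$ in $\{d>0\}$. Hence $d^+$, and likewise $d^-$, is a subsolution. So, for balls with any center,
\begin{equation}\label{eq:lmp}
\sup_{B_r}d^\pm\le C\|d^\pm\|_{2r}.
\end{equation}

The first lemma is well known (cf. \cite{CAF,LEE}). We include the proof.

\begin{lemma}\label{le:convex}
Every global solution $w$ is convex. If $w$ is monotone, then $K\neq\emptyset$, $-e_n\in\cC$, $e_n\notin\cC$, the complements of $K$ and $\cC$ are connected, and $w_n>0$ outside $K$.
\end{lemma}

\begin{proof}
If $K=\emptyset$, then $w$ is a nonnegative quadratic polynomial by the Evans-Krylov estimate. It is then convex and not monotone.

Let $K\ne\emptyset$, and suppose that $\inf_{\{w>0\}}w_{ee}=-\mu<0$ for a unit vector $e$. Take a minimizing sequence $y_k$ and let $r_k=\dist(y_k,K)$. A subsequence of $r_k^{-2}w(y_k+r_k\,\cdot)$ converges to some $v\ge0$, in $C^1_{loc}(\R^n)$ and in $C^2_{loc}(B_1\cup\{v>0\})$. Since $v_{ee}(0)=-\mu$, we have $v(0)>0$. By the strong maximum principle, $v_{ee}=-\mu$ in the component of $\{v>0\}$ containing $0$. Then $t\mapsto v(te)$ reaches zero with nonzero slope, which is impossible for a nonnegative $C^1$ function. As $D^2w=0$ a.e. in $K$, $w$ is convex.

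It follows that $\cC=\{e\mid w_e\le0\text{ in }\R^n\}$, and that for $y_0\in K$ the sets $(K-y_0)/R$ decrease to $\cC$ as $R\to\infty$. If $w$ is monotone, then $-e_n\in\cC$ and $e_n\notin\cC$. The complements of $K$ and $\cC$ are preserved by translations by $te_n$, $t>0$, and contain any given segment after such a translation with $t$ large. So they are connected. The strong maximum principle now gives $w_n>0$ outside $K$.
\end{proof}

\begin{lemma}\label{le:rate}
Let $w$ be as in Theorem \ref{thm:obs}. Then \eqref{eq:rate} holds for a quadratic form $q\ge0$ with $F(D^2q)=1$, and $q=0$ on $\cC$.
\end{lemma}

\begin{proof}
Assume that $0\in\partial K$ and $K\subset\{y\cdot\nu\le0\}$, where $|\nu|=1$. If $\cC$ contained $\nu^\perp$, then $w$ would depend on one variable and be a half space solution. So there is a unit vector $\xi\perp\nu$ with $\xi\notin\cC$.

\textit{Step 1. The function $h=w_n$ grows sublinearly.}
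By the Harnack inequality, for each compact $Y\subset\R^n\setminus\cC$ and all large $R$,
\begin{equation}\label{eq:harnack}
C_Y^{-1}h(R\nu)\le h\le C_Yh(R\nu)\quad\text{on }RY.
\end{equation}
Let $B_R^\nu=B_R\cap\{y\cdot\nu>0\}$. The Harnack inequality and Hopf's barrier show that if $0\le f\in\mathscr S$ in $B^\nu_R$ and $B_{\tau R}(z)\subset B_R^\nu$, then
\begin{equation}\label{eq:hopf}
f(y)\ge c(\tau)f(z)\,\frac{y\cdot\nu}R\quad\text{in }B^\nu_{R/2}.
\end{equation}
Thus the nonincreasing function $a(R)=\inf_{B_R^\nu}h/(y\cdot\nu)$ is comparable to $h(R\nu)/R$ for large $R$.

By \eqref{eq:harnack}, $h\ge c_1Ra(R)$ at the points $z=R(\xi/2+\tau\nu)$, $0\le\tau\le1/4$, with $c_1>0$ independent of $\tau$ and $R$. Fix $\tau=\min\{c_1/2,1/4\}$ and apply \eqref{eq:hopf} to $f=h-a(R)\,y\cdot\nu$. Since $f(z)\ge c_1Ra(R)/2$, we get $a(R/2)\ge(1+c)a(R)$ for all large $R$. Therefore $h(R\nu)\le CR^{1-\delta}$ for some $\delta\in(0,1)$.

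\textit{Step 2. The contact set is thin.}
Fix $M>0$ with $\overline{B_1(Me_n)}\cap\cC=\emptyset$. For large $R$, the convex set $K_R=(K\cap B_R)+MRe_n$ is disjoint from $K$, and $h\le CR^{1-\delta}$ on it. As $h$ is nondecreasing in $y_n$, integration along vertical segments gives $w\le CR^{2-\delta}$ on $K_R$. Since $w\geq0$ has bounded Hessian, $|Dw|^2\le Cw$. Also $\Delta w\ge c>0$ outside $K$, by convexity and ellipticity. The divergence theorem yields
$$|K\cap B_R|=|K_R|\le C\int_{K_R}\Delta w\le CR^{n-1}\sup_{K_R}|Dw|\le CR^{n-\delta/2}.$$

\textit{Step 3. Quadratic approximation.}
Let $v$ solve $F(D^2v)=1$ in $B_R$ with $v=w$ on $\partial B_R$. The ABP estimate gives $|v-w|\le CR^{2-\delta/(2n)}$, and in particular $|v|\le CR^2$. By the Evans-Krylov estimate, $v$ differs from its second order Taylor polynomial at $0$ by at most $CR^{-\alpha}r^{2+\alpha}$ in $B_r$, for $r\le R/2$.

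Take $R=r^{1+\varepsilon}$ with $\varepsilon>0$ small. We obtain $\eta\in(0,1)$ and, for every large $r$, a quadratic polynomial $P_r$ with $F(D^2P_r)=1$ and $|w-P_r|\le Cr^{2-\eta}$ in $B_r$. The coefficients of order $k$ of $P_{2r}-P_r$ are $O(r^{2-\eta-k})$. Summing over dyadic $r$ gives the first estimate in \eqref{eq:rate}, with $D^2q=\lim D^2P_r$. The second follows by interpolation with the Hessian bound. Finally $q=\lim_{R\to\infty}R^{-2}w(R\,\cdot)$ is nonnegative and vanishes on $\cC$.
\end{proof}

In particular $\dim\cC\le n-1$. Hypothesis \eqref{eq:H} is preserved by linear changes of variables. After such a change preserving the direction of $e_n$, we assume in the rest of this section and in the next one that
\begin{equation}\label{eq:norm}
DF(D^2q)=I.
\end{equation}
Let $B$ be a ball centered at $0$, or $\R^n$. If $\dim\cC\le n-2$, let $\cH(B)$ be the space of harmonic functions in $B$. If $\dim\cC=n-1$, let $\cH(B)$ be the space of continuous functions in $B$ which vanish on $\cC$ and are harmonic outside $\cC$.

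In the next two lemmas, $w$ and $\tilde w$ are as in Theorem \ref{thm:obs}, with the same $q$ and $\cC$.

\begin{lemma}\label{le:compact}
Let $v_k=w^{\ell_k,z_k}$ and $\tilde v_k=\tilde w^{\tilde\ell_k,\tilde z_k}$, where $\ell_k,\tilde\ell_k>0$ and all four parameters tend to $0$. Suppose that $f_k=(v_k-\tilde v_k)/\varepsilon_k$, with $\varepsilon_k>0$, is bounded in $L^2_{loc}(B)$. Then a subsequence converges to some $g\in\cH(B)$, in $L^2_{loc}(B)$ and locally uniformly in $B\setminus\cC$.
\end{lemma}

\begin{proof}
By \eqref{eq:lmp}, $f_k$ is locally uniformly bounded. A compact subset of $B\setminus\cC$ misses both contact sets for large $k$. So $v_k,\tilde v_k\to q$ in $C^2_{loc}(B\setminus\cC)$. The subdifferential of a convex function is continuous at a point of differentiability. Hence, by \eqref{eq:norm}, $f_k$ solves on such compact sets a linear equation $a^k_{ij}\partial_{ij}f_k=0$ with $a^k_{ij}\to\delta_{ij}$ uniformly. By the H\"older estimate, a subsequence converges locally uniformly in $B\setminus\cC$ to a harmonic function $g$. Since $|\cC|=0$, it also converges in $L^2_{loc}(B)$. If $\dim\cC\le n-2$, then $\cC$ is removable for locally bounded harmonic functions, and we are done.

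Let $\dim\cC=n-1$. The subsolution $f_k^+$ vanishes on the contact set of $v_k$, which contains $y_k+\cC$ for some $y_k\to0$. Let $z\in y_k+\cC$, $\overline{B_{2r}(z)}\subset B$ and $M=\sup_{B_{2r}(z)}f_k^+$. The set $B_r(z)\cap(z+\cC)$ contains a flat $(n-1)$-dimensional disc of radius $cr$, on which $f_k^+=0$. A barrier on each side of the disc gives $f_k^+\le M/2$ in a ball of radius $c'r$. The weak Harnack inequality for $M-f_k^+$ then gives $f_k^+\le(1-c'')M$ in $B_r(z)$. By iteration, $f_k^+\le C\dist(\cdot,y_k+\cC)^\sigma$ locally in $B$, with $C$ and $\sigma>0$ independent of $k$. The same argument applies to $f_k^-$, using $\tilde v_k$. Thus $g$ vanishes continuously on $\cC$.
\end{proof}

We shall use the following consequence of the monotonicity formula of Alt, Caffarelli and Friedman \cite{A-C-F} (see \cite[Section 2]{E-F-W}): \emph{if $g\in C(\R^n)$, both $g^+$ and $g^-$ are subharmonic, and $\sup_{B_t}g^+\cdot\sup_{B_t}g^-=o(t^2)$ as $t\to\infty$, then $g$ does not change sign.}

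\begin{lemma}\label{le:order}
If $w-\tilde w=o(|y|^\gamma)$ at infinity for some $\gamma\in(0,1)$, then $w\ge\tilde w$ in $\R^n$ or $w\le\tilde w$ in $\R^n$.
\end{lemma}

\begin{proof}
Suppose that $d=w-\tilde w$ changes sign, and let $M^\pm(r)=\sup_{B_r}d^\pm$. Let $r_k$ maximize $r^{-2\gamma}M^+(r)M^-(r)$ over $[k,\infty)$. Then
$$M^+(tr_k)M^-(tr_k)\le t^{2\gamma}M^+(r_k)M^-(r_k)\quad\text{for }t\ge1.$$
Since $M^\pm$ are nondecreasing, $M^\pm(tr_k)\le t^2M^\pm(r_k)$. Put
$$f_k=d(r_k\,\cdot)/\max\{M^+(r_k),M^-(r_k)\}.$$
By \eqref{eq:lmp}, $\|f_k\|_2\ge c$, and each of $\{f_k>0\}\cap B_2$ and $\{f_k<0\}\cap B_2$ has measure at least $c$.

Lemma \ref{le:compact} gives a limit $g\in\cH(\R^n)$, $g\not\equiv0$, with $\sup_{B_t}g^+\cdot\sup_{B_t}g^-\le t^{2\gamma}$ for $t\ge1$. As $g^\pm$ are subharmonic, $g$ has one sign, say $g\ge0$. Then $g>0$ in the connected set $\R^n\setminus\cC$. Hence $|\{f_k<0\}\cap B_2|\to0$, a contradiction.
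\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:obs}\textup{(i)}]
It remains to describe $\cC$. Let $V=\{q=0\}$ and $e\in V$. By \eqref{eq:rate}, $w(\cdot+e)-w=O(|y|^{1-\eta/2})$. Lemma \ref{le:order} shows that this difference has one sign, so $e\in\cC$ or $-e\in\cC$. A closed convex cone $\cC\subsetneq V$ with $\cC\cup(-\cC)=V$ is a half space of $V$.
\end{proof}

\section{A Liouville type theorem for the obstacle problem}

\begin{proof}[Proof of Theorem \ref{thm:obs}\textup{(ii)}]
Both solutions are invariant along $\cC\cap(-\cC)$. We rotate the coordinates, which preserves \eqref{eq:norm}, and drop these variables. By part (i), we may thus assume that $n\geq 2$ and
$$\cC=\{-te_n\mid t\ge0\},\qquad q=\frac12\sum_{j<n}q_jy_j^2,\quad q_j>0.$$
By separation of variables, every $g\in\cH(B)$ is a sum of homogeneous elements of $\cH(\R^n)$ which are orthogonal on spheres. Their degrees are $\nu=0,1,2,\dots$ if $n\ge3$, and $\nu=\frac12,1,\frac32,\dots$ if $n=2$. In particular
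\begin{equation}\label{eq:series}
\|g\|_r^2=\sum_\nu c_\nu r^{2\nu},\qquad c_\nu\ge0.
\end{equation}
The elements of degree less than $2$ are spanned by $y_1,\dots,y_{n-1},g_0,g_1$, where
\begin{align*}
&g_0=1,&&g_1=y_n&&\text{if }n\ge3,\\
&g_0=\RE(y_2+iy_1)^{1/2},&&g_1=\RE(y_2+iy_1)^{3/2}&&\text{if }n=2.
\end{align*}
Fix $\eta$ such that \eqref{eq:rate} holds for both solutions, and fix $\gamma_1$ with $\max\{\frac32,2-\eta\}<\gamma_1<2$.

\textit{Step 1. A three ball inequality.}
We claim that there is $L\geq1$ with the following property. If $\gamma\in\{\frac34,\gamma_1\}$, $\ell>0$, $d=w-\tilde w^{\ell,z}$ and $H_\gamma(r)=r^{-2\gamma}\|d\|_r^2$, then
\begin{equation}\label{eq:three}
2H_\gamma(r)\le H_\gamma(r/2)+H_\gamma(2r)\qquad\text{for }r\ge L(1+\ell+|z|).
\end{equation}
Otherwise, for one of the two values of $\gamma$, the inequality fails for some $d_k$ and $r_k$ with $(1+\ell_k+|z_k|)/r_k\to0$. The function $f_k=d_k(r_k\,\cdot)/\|d_k\|_{r_k}$ is a multiple of $w^{1/r_k,0}-\tilde w^{\ell_k/r_k,z_k/r_k}$, and
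$$\|f_k\|_1=1,\qquad 4^\gamma\|f_k\|_{1/2}^2+4^{-\gamma}\|f_k\|_2^2<2.$$
By Lemma \ref{le:compact} and Fatou's lemma, there is $g\in\cH(B_2)$ whose coefficients in \eqref{eq:series} satisfy
$$\sum c_\nu=1,\qquad\sum c_\nu(4^{\gamma-\nu}+4^{\nu-\gamma})\le2.$$
This is impossible, since $\gamma$ is not one of the degrees $\nu$.

By \eqref{eq:rate}, $H_{\gamma_1}(r)\to0$ as $r\to\infty$. A convex sequence which tends to zero is nonincreasing. So \eqref{eq:three} implies
\begin{equation}\label{eq:growth}
\|d\|_{2^jr}\le2^{j\gamma_1}\|d\|_r\qquad\text{for }j\in\mathbb N,\ r\ge L(1+\ell+|z|).
\end{equation}

\textit{Step 2. Matching at one large scale.}
Define $\Lambda f\in\R^n$ by
$$\Lambda_jf=f(e_j)-f(-e_j)\quad(j<n),\qquad\Lambda_nf=f(4e_n)-3f(e_n)+2f(e_n/4).$$
All these points lie outside $\cC$. On the span of $y_1,\dots,y_{n-1},g_0,g_1$, the kernel of $\Lambda$ is $\R g_0$. Moreover, if $f$ is convex and $C^1$, then
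\begin{equation}\label{eq:pos}
\Lambda_nf\ge\tfrac32\,\partial_nf(e_n).
\end{equation}
The map $\Psi(z',\ell)=\Lambda\tilde w^{\ell,(z',0)}$ is continuous for $\ell\ge0$, and
$$\Psi(z',0)=(-2q_1z_1,\dots,-2q_{n-1}z_{n-1},0).$$

Given $\varepsilon>0$, consider the box $[-\varepsilon,\varepsilon]^{n-1}\times[0,\ell_0]$ with $\ell_0\in(0,\varepsilon)$ small. For $j<n$ we have $\mp\Psi_j>0$ on the faces $z_j=\pm\varepsilon$. On the top face, $(e_n-(z',0))/\ell_0$ lies outside the contact set of $\tilde w$, so $\Psi_n>0$ by \eqref{eq:pos} and Lemma \ref{le:convex}. On the bottom face, $\Psi_n=0$. As $R\to\infty$, the vector $\Lambda w^{1/R,0}$ tends to $\Lambda q=0$, and its last component is positive by \eqref{eq:pos}. By the Poincar\'e-Miranda theorem, for all large $R$ it is the value of $\Psi$ at a point of the box, necessarily with $\ell>0$.

Let $R_k=2^k$. Since $\varepsilon$ is arbitrary, scaling back gives $\ell_k>0$ and $z_k\in\R^{n-1}\times\{0\}$, for large $k$, such that $d_k=w-\tilde w^{\ell_k,z_k}$ satisfies
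\begin{equation}\label{eq:match}
\Lambda\big(d_k(R_k\,\cdot)\big)=0,\qquad\ell_k+|z_k|=o(R_k).
\end{equation}

\textit{Step 3. Matching at all scales.}
If $\|d_k\|_{R_k}=0$ for some large $k$, then $d_k\equiv0$ by \eqref{eq:growth}, and the proof is finished. Otherwise, by \eqref{eq:growth} and Lemma \ref{le:compact}, a subsequence of $d_k(R_k\,\cdot)/\|d_k\|_{R_k}$ converges to some $g\in\cH(\R^n)$ with $\|g\|_1=1$ and $\|g\|_{2^j}\le2^{j\gamma_1}$. So $g$ contains only degrees less than $2$. Since $\Lambda g=0$, it is a multiple of $g_0$, whose degree is less than $3/4$. Hence $d_k$ satisfies $H_{3/4}(R_k/2)>H_{3/4}(R_k)$ for large $k$ in the subsequence.

Let $r_k$ be the smallest power of $2$ with $r_k\ge L(1+\ell_k+|z_k|)$. By \eqref{eq:three} and downward induction, $H_{3/4}(r)\ge H_{3/4}(2r)$ for all dyadic $r\in[r_k,R_k/2]$. Therefore
$$\|d_k\|_{2^jr_k}\le2^{3j/4}\|d_k\|_{r_k}\qquad\text{whenever }1\le2^j\le R_k/r_k.$$
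By \eqref{eq:match}, $R_k/r_k\to\infty$. Along a further subsequence, $(1,\ell_k,z_k)/r_k\to(\mu,\ell,z)$, where $z\perp e_n$ and $\mu+\ell+|z|\ge1/(2L)$. We pass to the limit in $r_k^{-2}d_k(r_k\,\cdot)$ and use \eqref{eq:lmp} to obtain
\begin{equation}\label{eq:sublinear}
w^{\mu,0}-\tilde w^{\ell,z}=O(|y|^{3/4}).
\end{equation}

If $\mu=\ell=0$, then $z\ne0$, and the left side $q-q(\cdot-z)$ is a nonconstant affine function. If exactly one of $\mu,\ell$ vanishes, then on the positive $y_n$-axis one of the two functions is constant, while the other grows at least linearly by Lemma \ref{le:convex}. Both cases contradict \eqref{eq:sublinear}. So $\mu,\ell>0$, and after replacing $w,\tilde w$ by $w^{\mu,0},\tilde w^{\ell,z}$ we may assume that $w-\tilde w=O(|y|^{3/4})$.

\textit{Step 4. Sliding.}
By \eqref{eq:rate}, Lemma \ref{le:order} applies to $w$ and $\tilde w(\cdot+\sigma e_n)$ for every $\sigma\in\R$. Thus $\R$ is the union of the closed sets
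$$I^+=\{\sigma\mid\tilde w(\cdot+\sigma e_n)\ge w\},\qquad I^-=\{\sigma\mid\tilde w(\cdot+\sigma e_n)\le w\}.$$
If $w(y)=0$, then $\tilde w(y+\sigma e_n)>0$ for large $\sigma$, so $I^+\ne\emptyset$. Exchanging the two solutions gives $I^-\ne\emptyset$. Since $\R$ is connected, $I^+\cap I^-\ne\emptyset$, which proves the theorem.
\end{proof}

\section{Explicit solutions in half spaces and slabs}

From now on we subtract an affine function and assume that $p(x')=\frac12x'^{\T}Ax'$. For $0<T\le\infty$ let $\Sigma_T=\R^{n-1}\times[0,T)$. A \emph{complete solution} is a function $u\in C(\Sigma_T)$ with the following properties: it is a smooth solution of \eqref{eq:sl} in the interior, $u(\cdot,0)=p$, and, if $T<\infty$, then $|Du(x)|\to\infty$ as $x$ tends to any point of $\{x_n=T\}$. For $T=\infty$ these are the solutions in Theorem \ref{thm:main}.

We record two elementary facts. If $\theta(M)\le\vartheta$, then $M\ge\cot\vartheta\,I$. If a symmetric $n\times n$ matrix $M$ has upper left block $A$, then by interlacing of eigenvalues
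\begin{equation}\label{eq:interlace}
\theta(A)<\theta(M)<\theta(A)+\pi.
\end{equation}

In this section we assume $\beta_0>0$, so that $0<\beta_0<\vartheta<\pi$. The construction below is that of Joyce \cite{J} (see also \cite{T-T-W}), adapted to the boundary data. Its parameters are a real $(n-1)\times(n-1)$ matrix $N$ and vectors $a,b\in\R^{n-1}$ such that
$$N^{\T}(I+A^2)N=I,\qquad a_j\ge0,\qquad a_jb_j=0\quad\text{for all }j.$$
The matrix $U=(I+iA)N$ is unitary. Let $m$ be the number of nonzero $a_j$, and put $\Pi(s)=\prod_j(1+2a_js)$.

If $m\ge1$ and $\beta\in(0,\pi)$, let $s_a(\beta)$ be the unique root of $\Pi(s)=\sin^2\beta_0/\sin^2\beta$ with $s>-1/(2\max a_j)$. Define $\beta(t)$ and $s(t)=s_a(\beta(t))$ by
$$\beta'=-\sum_j\frac{a_j}{1+2a_js},\qquad\beta(0)=\beta_0.$$
Then $\beta$ decreases to $0$ on a maximal interval $[0,T)$. As $\beta\to0$, both $s$ and $1/|\beta'|$ are comparable to $\beta^{-2/m}$. So $s\to\infty$ as $t\to T$, and
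\begin{equation}\label{eq:T}
T=\infty\quad\text{if and only if}\quad m\le2.
\end{equation}
If $m=0$, put $\beta\equiv\beta_0$, $s=t\cot\beta_0$ and $T=\infty$. In all cases, differentiation gives
\begin{equation}\label{eq:s}
s(0)=0,\qquad s'=\cot\beta,\qquad2\sin^2\beta_0\;s''=\Pi'(s).
\end{equation}
Set
$$\rho_j=(1+2a_js)^{1/2},\qquad\alpha_j(t)=\int_0^t\frac{a_j}{\rho_j^2},\qquad\omega_j=\rho_je^{-i\alpha_j},\qquad W(t)=U\diag(e^{-i\alpha_j}).$$
Note that $\beta+\sum\alpha_j=\beta_0$. Define $\zeta:\R^{n-1}\times[0,T)\to\mathbb C^n$ by
\begin{equation}\label{eq:model}
\begin{split}
\zeta'(\xi,t)&=U\big(\omega_j(t)\xi_j+ib_jt\big)_{j<n},\\
\zeta_n(\xi,t)&=t+i\Big((1+|b|^2)s(t)+b\cdot\xi-\frac12\sum_ja_j\xi_j^2\Big).
\end{split}
\end{equation}

\begin{lemma}\label{le:model}
The image of $\zeta$ is $\{x+iDu(x)\mid x\in\Sigma_T\}$ for a complete solution $u=u_{N,a,b}$. This solution is real analytic in $\Sigma_T$, has degree at most two in $x'$, and satisfies
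\begin{equation}\label{eq:neumann}
u_n(N\xi,0)=b\cdot\xi-\frac12\sum_ja_j\xi_j^2.
\end{equation}
If $m\le2$, it has the behavior stated in Theorem \ref{thm:main}\textup{(iii)}.
\end{lemma}

\begin{proof}
We have $\omega_j'/\omega_j=-ia_j\rho_j^{-2}(1+is')$, and $\omega_j=1$ whenever $b_j\ne0$. Hence $\IM(\overline{\partial_{\xi_j}\zeta}\cdot\partial_{\xi_k}\zeta)=0$ and
$$\IM(\overline{\partial_{\xi_j}\zeta}\cdot\partial_t\zeta)=(-a_j\xi_j+b_j)-(b_j-a_j\xi_j)=0.$$
So $\zeta$ is Lagrangian. Its Jacobian determinant is
$$\det U\cdot\prod_j\omega_j\cdot(1+i\cot\beta)\Big(1+|b|^2+\sum_j\frac{a_j^2\xi_j^2}{\rho_j^2}\Big).$$
By \eqref{eq:beta0}, the argument of this number is, modulo $\pi$,
\begin{equation}\label{eq:arg}
\sum_j\arctan\lambda_j(A)-\sum_j\alpha_j+\frac\pi2-\beta=\Theta.
\end{equation}

Let $[0,T_1)\subset[0,T)$ be the maximal interval on which $X(t)=\RE W(t)$ is invertible. Note that $X(0)=N$. On $\Sigma_{T_1}$ the map $\RE\zeta$ is a diffeomorphism onto $\Sigma_{T_1}$, affine in $\xi$. So this part of the image is the gradient graph of an analytic function $u$ with $u(0)=0$. At $t=0$ we find $u=p$ and \eqref{eq:neumann}. The matrix $D^2_{x'}u=A(t)$ depends only on $t$, and $W=(I+iA(t))X$. Taking determinants and using continuity, we get
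$$\theta(A(t))=\theta(A)+\sum_j\alpha_j=\vartheta-\beta<\vartheta.$$
Also $A'(t)\le0$, since $u_n=\IM\zeta_n$ is concave in $x'$. Thus $\cot\vartheta\,I\le A(t)\le A$, and $X^{-1}=W^{-1}(I+iA(t))$ is bounded. Therefore $T_1=T$.

By \eqref{eq:arg}, $\theta(D^2u)$ is a constant congruent to $\vartheta$ modulo $\pi$. It equals $\vartheta$, by \eqref{eq:interlace} at $t=0$. If $T<\infty$, $t\to T$ and $\zeta'$ stays bounded, then $\xi$ stays bounded and $\IM\zeta_n\to\infty$. So $u$ is complete.

If $m=0$, then $\zeta$ is linear and $u$ is quadratic. By \eqref{eq:s} and $s\to\infty$, we have $s\sim ct^2$ if $m=1$ and $s\sim ce^{\gamma t}$ if $m=2$, with $c,\gamma>0$. For fixed $x'$, the bound on $X^{-1}$ gives $\rho_j\xi_j=O(t)$. Hence $u_n(x',t)=(1+|b|^2)s(t)+O(t)$, and we integrate in $t$.
\end{proof}

We call \emph{explicit solutions} the complete solutions
\begin{equation}\label{eq:family}
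\ell^2u_{N,a,b}\Big(\frac{x'-x_0'}\ell,\frac{x_n}\ell\Big)+cx_n+p(x')-p(x'-x_0'),\qquad\ell>0,\ x_0'\in\R^{n-1},\ c\in\R.
\end{equation}
Every concave polynomial of degree at most two is the normal derivative on $\{x_n=0\}$ of one of them, and $m$ is the rank of its Hessian. To see this, diagonalize the Hessian simultaneously with $I+A^2$, complete the squares, and use \eqref{eq:neumann}.

The next lemma prescribes the limit $W(T)=\lim_{t\to T}W(t)$. It is the analogue of prescribing the angles of a Lawlor neck \cite{LA}.

\begin{lemma}\label{le:angles}
Let $A_*\le A$ be symmetric with $\theta(A_*)=\vartheta$. Then there are $N$ and $a\ne0$ such that
$$W(T)\R^{n-1}=(I+iA_*)\R^{n-1},\qquad\ker(A-A_*)=\operatorname{span}\{Ne_j\mid a_j=0\}.$$
\end{lemma}

\begin{proof}
Put $J=A-A_*\ge0$ and $N_0=(I+A^2)^{-1/2}$, and let $U_0=(I+iA)N_0$. For $0\le\tau\le1$ consider the Lagrangian subspace
$$\mathcal L_\tau=U_0^{-1}\big(I+i(A-\tau J)\big)\R^{n-1}=N_0(I+A^2-\tau AJ-i\tau J)\R^{n-1}.$$
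Like every Lagrangian subspace, it has the form $O\diag(e^{-i\psi_j})\R^{n-1}$ with $O$ real orthogonal and $\psi_j\in[0,\pi)$. The numbers $e^{-2i\psi_j}$ are the eigenvalues of $YY^{\T}$, for any unitary $Y$ with $\mathcal L_\tau=Y\R^{n-1}$. So they vary continuously with $\tau$. For $\tau>0$, the number of vanishing $\psi_j$ is $\dim(\mathcal L_\tau\cap\R^{n-1})=\dim\ker J$. Hence $\sum\psi_j$ is continuous on $(0,1]$.

For $z=N_0(I+A^2-\tau AJ-i\tau J)v$ with $v$ real, and for small $\tau$,
$$\RE z\cdot\IM z=-\tau v^{\T}Jv+O(\tau^2|Jv|^2)\le0.$$
This forces $\psi_j\le\pi/2$, and so $\psi_j\to0$ as $\tau\to0$. Taking determinants gives $\sum\psi_j\equiv\theta(A-\tau J)-\theta(A)$ modulo $\pi$, and by continuity the two sides are equal. At $\tau=1$ we get $\sum\psi_j=\beta_0$. With $N=N_0O$ we have
$$(I+iA)\R^{n-1}=U\R^{n-1},\qquad(I+iA_*)\R^{n-1}=U\diag(e^{-i\psi_j})\R^{n-1}.$$
Intersecting these subspaces shows that $\ker J$ is spanned by the vectors $Ne_j$ with $\psi_j=0$.

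It remains to find $a$ with $\alpha_j(T)=\psi_j$ for all $j$. Using $\beta$ as the variable,
$$\alpha_j(T)=\int_0^{\beta_0}\frac{a_j(1+2a_js_a(\beta))^{-1}}{\sum_ka_k(1+2a_ks_a(\beta))^{-1}}\,d\beta.$$
The integrand lies in $[0,1]$ and is continuous in $a\neq0$. So $a\mapsto\alpha(T)/\beta_0$ is a continuous map of the simplex $\{a_j\ge0,\ \sum a_j=1\}$ into itself, and $\alpha_j(T)=0$ exactly when $a_j=0$. A continuous self-map of a simplex which sends each face into itself is onto, by Brouwer degree.
\end{proof}

\section{Liouville type theorems in half spaces}

In this section we prove the following result, which contains Theorem \ref{thm:main}.

\begin{thm}\label{thm:slab}
If $u$ is a complete solution in $\Sigma_T$, $0<T\le\infty$, then $\beta_0>0$ and $u$ is one of the explicit solutions \eqref{eq:family}.
\end{thm}

Fix $0<\delta<(\pi-\vartheta)/n$ and let $\kappa=\cot\delta$, so that $\kappa+\cot\vartheta>0$. If $u$ is a complete solution, then $D^2u\ge\cot\vartheta\,I$. So $\phi=u+\frac\kappa2|x|^2$ is uniformly convex, and $A_\kappa=A+\kappa I>0$. We define the \emph{transform} of $u$ by
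\begin{equation}\label{eq:transform}
w(y)=\sup_{x\in\Sigma_T}\big(x\cdot y-\phi(x)\big)-\frac12y^{\T}Ey,\qquad E=\diag(A_\kappa^{-1},0).
\end{equation}
By Legendre duality, $w$ determines $T$ and $u$.

\begin{lemma}\label{le:transform}
If a complete solution exists, then $\beta_0>0$. When $\beta_0>0$, there is an operator $F$ satisfying \eqref{eq:H}, depending only on $\Theta$, $A$ and $\kappa$, such that the transform $w$ of any complete solution is a monotone global solution with $\sup w_n=T$.
\end{lemma}

\begin{proof}
Extend $\phi$ to a closed convex function, equal to $+\infty$ outside $\overline{\Sigma_T}$. Its conjugate $\phi^*$ is finite and has bounded Hessian, by uniform convexity. The point $x(y)=D\phi^*(y)$ is the unique maximizer of $x\cdot y-\phi(x)$. By completeness and \cite[Theorem 25.6]{R}, $\phi$ has no subgradient on $\{x_n=T\}$, so $x(y)\in\Sigma_T$. The term subtracted in \eqref{eq:transform} is the maximum over $\{x_n=0\}$. Hence
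\begin{equation}\label{eq:Dw}
w\ge0,\qquad Dw=x(y)-Ey,\qquad w_n=x_n(y),\qquad\{w>0\}=\{x_n(y)>0\}.
\end{equation}
In particular $w_n\ge0$ and $\sup w_n=T$. In $\{w>0\}$ the function $w$ is smooth, and $E+D^2w=(D^2u+\kappa I)^{-1}$.

Define
$$g(\mu)=\arctan\big((1+\kappa^2)\mu-\kappa\big)+\arctan\kappa,\qquad G(Z)=\sum_{i=1}^ng\big(\lambda_i(E+Z)\big)-\theta(A).$$
Then $g(0)=0$, $g(+\infty)=\pi-\delta>\vartheta$, and $g(\mu)=\arccot(\mu^{-1}-\kappa)$ for $\mu>0$. The operator $G$ is smooth and uniformly elliptic on bounded sets, and
$$G(0)=0,\qquad G(D^2w)=\beta_0\quad\text{in }\{w>0\}.$$
If $w>0$ everywhere, then $w_n$ is a positive entire solution of a linear uniformly elliptic equation. It is then a positive constant, which contradicts $w\ge0$. So some ball in $\{w>0\}$ touches $\{w=0\}$. If $\beta_0\le0$, then $w$ is a positive supersolution of a linear uniformly elliptic equation in that ball, and Hopf's lemma contradicts $Dw=0$ at the touching point. Thus $\beta_0>0$.

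We now construct $F$. The inequality $G(Z)\le\beta_0$ is equivalent to
$$\sum_{i=1}^n\arctan\lambda_i\big(\kappa I-(1+\kappa^2)(E+Z)\big)\ge\frac{n\pi}2-n\delta-\vartheta.$$
The right side exceeds $(n-2)\pi/2$, so $\{G\le\beta_0\}$ is convex by \cite[Lemma 2.1]{Y}. It contains $0$ in its interior. Hence $DG(Z)\cdot Z>0$ on the hypersurface $\{G=\beta_0\}$. Since $g(+\infty)>\vartheta$, the set
$$\Gamma_0=\{Z\mid G(Z)=\beta_0,\ E+Z\ge0\}$$
is compact, and it contains a positive multiple of every nonzero $Z\ge0$. Let $\Gamma$ be a compact neighborhood of $\Gamma_0$ in $\{G=\beta_0\}$, and put
$$F(M)=\max_{Z\in\Gamma}\frac{DG(Z)\cdot M}{DG(Z)\cdot Z}.$$
This operator is convex, uniformly elliptic and positively homogeneous of degree one. By convexity of $\{G\le\beta_0\}$, $F=1$ on $\Gamma$. As rays from $0$ cross $\Gamma$ transversally, $F$ is smooth near $\Gamma_0$. By homogeneity,
\begin{equation}\label{eq:level}
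\{Z\ge0\mid F(Z)=1\}\subset\Gamma_0.
\end{equation}
So \eqref{eq:H} holds. Finally, $D^2w\in\Gamma_0$ in $\{w>0\}$ and $D^2w=0$ a.e. in $\{w=0\}$, which gives \eqref{eq:obs}.
\end{proof}

\begin{lemma}\label{le:onto}
Let $\beta_0>0$ and let $F$ be as in Lemma \ref{le:transform}. Then every monotone global solution $w$ is the transform of an explicit solution.
\end{lemma}

\begin{proof}
Let $\tilde w$ denote the transform of $u_{N,a,b}$. A direct computation shows that the transform of \eqref{eq:family} is $\tilde w^{\ell,z}$ with $z=(A_\kappa x_0',c)$. So it suffices to find $N,a,b$ with $w=\tilde w^{\ell,z}$ for some $\ell>0$ and $z\in\R^n$. By \eqref{eq:Dw} and \eqref{eq:neumann},
\begin{equation}\label{eq:K}
\{\tilde w=0\}=\Big\{(A_\kappa N\xi,y_n)\ \Big|\ y_n\le b\cdot\xi-\frac12\sum_ja_j\xi_j^2\Big\}.
\end{equation}
For $a=0$, the translates of these sets are all the half spaces lying below a graph over $\R^{n-1}$. A global solution with such a contact set depends on one variable and is determined by that set. This settles the case of half space solutions.

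Otherwise, let $q$ and $\cC$ be given by Theorem \ref{thm:obs}(i). Then $D^2q=\diag(Q,0)$ with $Q\ge0$, $Q\neq0$, and
$$\cC=\{y\mid Qy'=0,\ y_n\le l(y')\}$$
for a linear function $l$ on $\ker Q$. Define $A_*$ by
$$(A_*+\kappa I)^{-1}=A_\kappa^{-1}+Q.$$
Then $A_*\le A$, and \eqref{eq:level} gives $\theta(A_*)=\vartheta$. Moreover $A-A_*=(A_*+\kappa I)QA_\kappa$, so $\ker Q=A_\kappa\ker(A-A_*)$. Take $N$ and $a$ from Lemma \ref{le:angles}. Put $b_j=l(A_\kappa Ne_j)$ if $a_j=0$, and $b_j=0$ otherwise. By \eqref{eq:K}, the contact set of $\tilde w$ has recession cone $\cC$. In particular $\tilde w$ is not a half space solution, and it has a blow-down with Hessian $\diag(\tilde Q,0)$.

To find $\tilde Q$, let $v_*\in\R^{n-1}$ and choose $v\in\R^{n-1}$ with $W(T)v=(I+iA_*)v_*$. In \eqref{eq:model} take $\xi_j=sv_j/\rho_j$ and let $t\to T$. Then $s\to\infty$, and $t=o(s)$ because $s'\to\infty$. Hence $\zeta'/s\to(I+iA_*)v_*$ and $\zeta_n=O(s)$. The points $x=\RE\zeta$ and $y=\IM\zeta+\kappa x$ therefore satisfy
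$$y=O(s),\qquad x'/s\to v_*,\qquad y'/s\to(A_*+\kappa I)v_*.$$
By \eqref{eq:Dw} and \eqref{eq:rate} for $\tilde w$, we have $x'=(A_\kappa^{-1}+\tilde Q)y'+o(s)$. Since $v_*$ is arbitrary, $A_\kappa^{-1}+\tilde Q=(A_*+\kappa I)^{-1}$, that is, $\tilde Q=Q$. Theorem \ref{thm:obs}(ii) now gives $w=\tilde w^{\ell,z}$.
\end{proof}

\begin{proof}[Proofs of Theorems \ref{thm:slab} and \ref{thm:main}]
Since the transform determines the solution, Theorem \ref{thm:slab} follows from Lemmas \ref{le:transform} and \ref{le:onto}. By \eqref{eq:T}, the solutions in the half space are exactly the explicit solutions with $m\le2$. Lemma \ref{le:model} and the observation after \eqref{eq:family} then give (i), (iii) and the range of the map in (ii). This map is injective, because the equation determines all derivatives of $u$ on $\{x_n=0\}$ from $p$ and $u_n(\cdot,0)$, and the solutions are analytic in $\overline{\R^n_+}$.
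\end{proof}

\section{Application to exterior domains}

We use the following standard result \cite{LEE} (see also \cite{F-S}). For $F$ convex and uniformly elliptic with $F(0)=0$, problem \eqref{eq:obs} has a solution $v$ in $B_R$ with any given continuous nonnegative boundary values, and
\begin{equation}\label{eq:C11}
\|D^2v\|_{L^\infty(B_{R/2})}\le C\Big(1+R^{-2}\sup_{B_R}v\Big),
\end{equation}
where $C$ depends only on $n$ and the ellipticity constants.

\begin{proof}[Proof of Theorem \ref{thm:ext}]
By \eqref{eq:interlace} at a boundary point, $\beta_0>0$. Let $\kappa$ and $F$ be as in Section 5.

\textit{Step 1. Extension and transform.}
Fix $\kappa_0\in(-\cot\vartheta,\kappa)$ and let $\phi_0=u+\frac{\kappa_0}2|x|^2$. Then $D^2\phi_0\ge cI$, so integration along rays shows that $\phi_0$ grows at least quadratically. Let $p_0=p+\frac{\kappa_0}2|x'|^2$, and let $\hat p_0$ be the supremum of the tangent affine functions of $p_0$ at points with $|x'|\le2$. For large $M$, the convex function $\psi=\hat p_0(x')+Mx_n$ satisfies $\psi\ge\phi_0$ for $1\le|x|\le2$. It also satisfies $\psi<\phi_0$ for large $|x|$.

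Define $\hat\phi_0=\psi$ for $|x|\le2$ and $\hat\phi_0=\max\{\psi,\phi_0\}$ for $|x|\ge1$. This function is locally convex, hence convex, in $\overline{\R^n_+}$, and it equals $p_0$ on the boundary. Thus $\phi=\hat\phi_0+\frac{\kappa-\kappa_0}2|x|^2$ is uniformly convex and Lipschitz on bounded sets. It equals $p+\frac\kappa2|x'|^2$ on the boundary, and $u+\frac\kappa2|x|^2$ for large $|x|$.

Define $w$ by \eqref{eq:transform} with $T=\infty$. As before, $D^2w$ is bounded and \eqref{eq:Dw} holds. Also $w$ is convex in $y_n$, and $w_n$ is unbounded. The subgradients of $\phi$ on bounded subsets of $\R^n_+$ are bounded. Hence there is $R_0$ such that $w$ solves \eqref{eq:obs} outside $\overline{B_{R_0}}$. There $w_n$ is a subsolution, since it is nonnegative and belongs to $\mathscr S$ where it is positive.

\textit{Step 2. A global solution at bounded distance.}
For $R>R_0$ let $v_R$ solve \eqref{eq:obs} in $B_R$ with $v_R=w$ on $\partial B_R$. The functions $(w-v_R)^\pm$ are subsolutions in $B_R\setminus\overline{B_{R_0}}$, so they attain their maxima in $\overline{B_{R_0}}$. As $v_R\ge0$, this gives $w-v_R\le C$. We claim that $M_R=\max(v_R-w)$ is also bounded as $R\to\infty$.

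Suppose that $M_R\to\infty$ along a sequence. The function $f_R=M_R-v_R+w\ge0$ vanishes somewhere in $\overline{B_{R_0}}$, and it solves a linear uniformly elliptic equation with uniformly bounded right side. By the Harnack inequality and the H\"older estimate, a subsequence converges locally uniformly to some $f$ with $0\le f\le C(1+|y|^2)$. In particular $v_R\to\infty$ locally uniformly. So $P=w-f=\lim(v_R-M_R)$ solves $F(D^2P)=1$ in $\R^n$, and it is a quadratic polynomial by the Evans-Krylov estimate.

Now $\mathcal M^-(D^2f)\le F(D^2w)-1\le C\chi_{B_{R_0}}$. The weak Harnack inequality with $L^n$ right side gives $\varepsilon>0$ such that
\begin{equation}\label{eq:weak}
\Big(\frac1{|B_r|}\int_{B_r}f^\varepsilon\Big)^{1/\varepsilon}\le Cr\qquad\text{for large }r.
\end{equation}
Hence $r^{-2}w(r\,\cdot)$ converges locally in measure to the quadratic part of $P$. That quadratic form is then nondecreasing in $y_n$, so it is independent of $y_n$, and $\partial_nP$ is constant. By convexity in $y_n$,
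$$0\le w_n(y)\le\frac{w(y+re_n)-w(y)}r\le\partial_nP+\frac{f(y+re_n)}r.$$
By \eqref{eq:weak}, the averages of $w_n^\varepsilon$ over $B_{2r}$ are bounded. The local maximum principle in the balls $B_{r/2}(y)$, $|y|=r$, then shows that $w_n$ is bounded. This contradiction proves the claim.

By \eqref{eq:C11}, a subsequence of $v_R$ converges to a global solution $v$ with $|v-w|\le C$.

\textit{Step 3. Conclusion.}
The function $v$ is convex by Lemma \ref{le:convex}, and it is bounded on each ray in the direction $-e_n$. So $v_n\ge0$. If $v_n$ were bounded, then so would be $w_n$, by convexity in $y_n$. Hence $v$ is monotone and $\sup v_n=\infty$. By Lemmas \ref{le:onto} and \ref{le:transform}, $v$ is the transform of an explicit solution $u_\infty$ with $T=\infty$. The Legendre transform preserves uniform distance, so $u-u_\infty$ is bounded.

Finally, suppose that two solutions in Theorem \ref{thm:main} have bounded difference. By (i), the difference depends only on $x_n$. So their normal derivatives on the boundary differ by a constant $c$. By (ii), the difference is $cx_n$, and therefore $c=0$.
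\end{proof}

\end{document}
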